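\documentclass{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\ach}{\widehat{\rm ch}_2}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\st}[2]{\bigskip\noindent{\bf #1.} {\it #2}\bigskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\Box$}

\title{Arithmetic discriminants and finite monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Consider a hermitian vector bundle $E$ of rank $r$ on an arithmetic surface, with semistable geometric generic fibre. By the arithmetic Bogomolov inequality of Miyaoka, Moriwaki \cite{M1} and Soul\'e \cite{S1}, the discriminant
$$
\Delta(E)=2r\,\hat c_2(E)-(r-1)\,\hat c_1(E)^2
$$
is nonnegative. In this paper we determine when it vanishes. This happens exactly when $E$ becomes, on a cover which is \'etale over the generic fibre, the product of a line bundle by a constant bundle (Theorem~3). As a consequence, in every dimension, a semistable bundle of degree zero with vanishing $\ach$ has finite monodromy (Corollary~2). This answers a question asked by Moriwaki in 1994 (\cite{M3}, Question~3.3; see also \cite{M1}, Question~F). We deduce these results from a gap theorem (Theorem~2 and Corollary~1): if the generic fibre is polystable and splits into line bundles on no finite \'etale cover, the normalized discriminant is at least a positive constant depending only on the curve and on $r$.

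\smallskip

Semistability inequalities underlie Soul\'e's estimates for the successive minima of cohomology lattices \cite{S1}, \cite{S2}, \cite{S3}. For instance, the combination of the height of a projective curve and of the mean of the logarithmic minima studied in \cite{S3} is, up to a bounded term, a multiple of the discriminant of the kernel of the evaluation map. As for the case of equality, Moriwaki showed that $E$ is then projectively flat \cite{M2}, and he answered his question when the monodromy is abelian \cite{M3}. That case comes down to the fact that points of N\'eron--Tate height zero are torsion. In the opposite direction, Gasbarri \cite{Gas} bounded the height of the bundles coming from the fundamental group scheme. Langer's examples \cite{Lan} show that finite monodromy does not follow from \'etale triviality modulo almost all primes. Our Theorem~2 is an analogue for vector bundles of Breuillard's height gap theorem for linear groups \cite{Br}.

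\smallskip

The proof applies Bost's slope method \cite{Bo} to the lattice of polynomial functions on $\Hom(E_x,E)$ with a pole along a section $x$. When the discriminant is small this lattice has many short vectors, and they must vanish to high order at the identity of $E_x$. A zero estimate (Theorem~1) then makes them vanish on the whole monodromy group. We derive this estimate from the positivity of direct images, as Esnault and Viehweg did for Dyson's lemma \cite{EV}. On the other hand, an almost law of Thom \cite{T} provides short polynomials which do not vanish on that group, unless it is virtually abelian. The idea of getting a height gap from an almost law is taken from Chen, Hurtado and Lee \cite{CHL}.

\section{Multiplicities on flat bundles}

\subsection{}

Let $C$ be a smooth connected projective complex curve of genus $g$, and $t$ a local coordinate at a point $x\in C$. A hermitian holomorphic bundle is {\it flat} when its curvature is zero. A nonzero subsheaf of a flat bundle has degree at most zero, with equality only if it is a parallel subbundle. Hence a flat bundle of rank $\rho$, twisted by $\cO(ax)$ with $a\geq0$, has at most $(a+1)\rho$ independent sections, and exactly $(a+1-g)\rho$ if $a\geq 2g-1$.

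Let $W$ be a flat bundle of rank $N\geq2$ and $\Gamma$ its monodromy group at $x$. Denote by $P_n$ the space of homogeneous polynomials of degree $n$ on $W_x$, and by $D_n=\binom{n+N-1}{N-1}$ its dimension. In the flat trivialization near $x$, a section $s$ of $\Sym^nW^\vee\otimes\cO(ax)$ over $C$ has an expansion
\begin{equation}\label{exp}
s=t^{-a}\sum_{i\geq0}t^is_i,\qquad s_i\in P_n .
\end{equation}
If $s\neq0$, then $s_i\neq0$ for some $i\leq a$. Given an affine subspace $Z\subset W_x$, possibly a point, and an integer $w\geq1$, we put
$$
v_{Z,w}(s)=\min_i\,(wi+\ord_Zs_i).
$$

\st{Theorem 1}{Let $k,m,w$ be positive integers such that $n=km$ and $waD_k<m$, and let $y\in W_x-\{0\}$. If $v_{y,w}(s)\geq Nm$, then every $s_i$ vanishes to order at least $m$ at every point of the orbit $\Gamma y$.}

\pf Choose a point $x_1\neq x$ and a $w$-th root of $\cO(x+(w-1)x_1)$. They define a cyclic cover $f:C'\to C$ of degree $w$, totally ramified over $x$, with a local coordinate $t'$ such that $t'^w=t$. As $f$ factors through no nontrivial \'etale cover, $f^*W$ has monodromy group $\Gamma$. Pulling back replaces $a$ by $wa$, and $v_{y,1}(f^*s)=v_{y,w}(s)$. So we may assume that $w=1$, and that $s\neq0$.

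Let $p:{\mathbb P}\to C$ be the bundle of lines in $W$. Let $D\subset{\mathbb P}$ be the divisor of $s$, and $J$ the multiplier ideal of $D/m$. The multiplicity of $D/m$ at $[y]$ is at least $N=\dim{\mathbb P}$, so $J$ vanishes at $[y]$. Conversely, $D$ has multiplicity at least $m$ at every zero of $J$ (\cite{Laz}, 9.3.2 and 9.5.13). It is enough to show that the zero set of $J$ is invariant under parallel transport. Indeed $\sum t^is_i$ then has order at least $m$ at each point of $\Gamma y$, for all small $t$.

Over $C$, the divisor $D/m$ is numerically equivalent to $\cO(k)$, and $\omega_{{\mathbb P}/C}$ to $\cO(-N)$. The relative form of Nadel's vanishing theorem (\cite{Laz}, \S9.4) gives $R^ip_*J(j)=0$ when $i>0$ and $j+N>k$. Since the fibres have dimension $N-1$, we get $R^ip_*J(k-i)=0$ for all $i>0$. By relative regularity (\cite{Laz}, 1.8.24), $J(k)$ is generated by
$$
{\mathcal F}=p_*J(k)\subset\Sym^kW^\vee .
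$$
It remains to prove that $\deg{\mathcal F}\geq0$, since ${\mathcal F}$ is then parallel.

We use the following theorem (\cite{PT}; \cite{HPS}, Theorem~21.1 and \S25). Let $p$ be a projective surjective map of complex manifolds, and $L$ a line bundle with a singular metric of semipositive curvature and multiplier ideal $J$. Then integration along the fibres defines on $p_*(\omega_p\otimes L\otimes J)$, and hence on its determinant, a singular metric of semipositive curvature.

Take $L=\cO(k+N)\otimes p^*\det W$, so that $\omega_p\otimes L=\cO(k)$. Choose a smooth metric on $\cO(ax)$, with Chern form $\alpha$, and multiply the natural norm of $L$ by $\Vert s\Vert^{-1/m}$. The multiplier ideal of this metric is $J$. Since $W$ is flat, the form $c_1(\cO(1))$ is semipositive, and the Chern current of $L$ is
$$
N\,c_1(\cO(1))+\frac1m\,\delta_D-\frac1m\,p^*\alpha\ \geq\ -\frac1m\,p^*\alpha .
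$$
Apply the theorem over small discs of $C$, after correcting the metric by a potential of $\alpha/m$. This correction only multiplies the fibre integrals by a function on the disc. So the Chern current of $\det{\mathcal F}$ is at least $-(\rk{\mathcal F})\,\alpha/m$. Therefore the integer $\deg{\mathcal F}$ is at least $-aD_k/m>-1$. \fin

\subsection{}

From now on $W=\Hom(E_x,E)$, where $E$ is flat of rank $r\geq2$. Thus $N=r^2$, and the monodromy group $\Gamma$ of $E$ acts on $W_x=\End(E_x)$ by left multiplication. The orbit of the identity is $\Gamma$ itself.

\st{Lemma 1}{Assume that $E$ is stable and $w\geq r$. Let $V\subset E_x$ be a subspace of dimension $r'$, and $Z=\Hom(E_x,V)$. If $s\neq0$, then
$$
v_{Z,w}(s)\leq wa+n(1-r'/r).
$$}

\pf Let $f:C'\to C$ be the cover used above, $x'$ the point over $x$, and $E'\subset f^*E$ the sheaf of sections whose value at $x'$ lies in $V$. Its slope is $-(1-r'/r)\geq-1$. Suppose that $E'$ is not semistable. Its maximal destabilizing subsheaf is Galois invariant, so it is a subsheaf of full rank in $f^*E_1$ for a proper nonzero subbundle $E_1\subset E$. As $\deg E_1\leq-1$, its slope is at most $-w/(r-1)<-1$, which is absurd.

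So $W'=\Hom(E_x,E')$ and $\Sym^nW'^\vee$ are semistable. If $z$ is a linear form on $W_x$ vanishing on $Z$, then $z/t'$ is a local section of $W'^\vee$. Hence $f^*s$ is a nonzero section of $\Sym^nW'^\vee\otimes\cO((wa-v_{Z,w}(s))x')$, and the slope of this bundle must be nonnegative. \fin

\subsection{}

Let $I(n,m)\subset P_n$ be the space of polynomials vanishing to order at least $m$ at every point of $\Gamma$, and $h(n,m)$ its codimension.

\st{Lemma 2}{If $n$ is even and $1\leq m\leq n/2$, then
$$
h(n,Nm)\leq N^N\,h(n/2,m)\qquad\mbox{and}\qquad h(n/2,m)\geq D_{m-1}.
$$}

\pf As $\Gamma$ is countable, some linear form vanishes nowhere on it. Multiplication by this form shows that $h(n,m)$ is nondecreasing in $n$. Fix linear coordinates $z_1,\ldots,z_N$ and a monomial order. Then $h(n,Nm)$ counts the monomials $z^\alpha$ of degree $n$ which are not leading monomials of elements of $I(n,Nm)$. For such a monomial write $\alpha=N\alpha'+\alpha''$ with $0\leq\alpha''_j<N$. If $z^{\alpha'}$ were the leading monomial of some $f\in I(|\alpha'|,m)$, then $z^\alpha$ would be that of $f^Nz^{\alpha''}\in I(n,Nm)$. Each $\alpha''$ determines $|\alpha'|\leq n/2$, and so leaves at most $h(n/2,m)$ choices for $\alpha'$. This gives the first inequality. For the second one, vanishing to order $m$ at a single point already imposes $D_{m-1}$ independent conditions. \fin

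\subsection{}

A group is {\it virtually abelian} when it has an abelian subgroup of finite index.

\st{Lemma 3}{There are an integer $d=d(r)\geq1$ and a polynomial $F(y_1,y_2,y_3)$ in three $r\times r$ matrices, with integer coefficients, such that:

{\rm i)} $F$ is homogeneous of degree $d$ in each $y_j$, and invariant under simultaneous conjugation;

{\rm ii)} $|F|\leq e^{-4}$ on $U(r)^3$;

{\rm iii)} if a subgroup $\Gamma\subset U(r)$ is not virtually abelian and $G'$ is a component of its Zariski closure in $GL_r({\mathbb C})$, then $F$ is not identically zero on $G'^3$.}

\pf By \cite{T}, for every $\eta>0$ there is a nontrivial word $u$ in the free group on two letters such that $\Vert u(\gamma,\gamma')-1\Vert\leq\eta$ for all $\gamma,\gamma'\in U(r)$, in operator norm. Take $\eta=e^{-4}/r$. Substituting scalar matrices shows that both exponent sums of $u$ vanish. If $\ell$ is the length of $u$, then
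$$
F=\det(y_1y_2y_3)^\ell\,\bigl({\rm tr}\,u(y_1^{-1}y_2,\,y_1^{-1}y_3)-r\bigr)
$$
satisfies i) and ii) with $d=r\ell$.

In case iii), the identity component of the closure of $\Gamma$ in $U(r)$ is a nonabelian compact connected Lie group. It therefore contains two elements $\gamma,\gamma'$ generating a free group of rank two. The unitary matrix $u(\gamma,\gamma')$ is not the identity, so its trace is not $r$. For $y\in G'$, the point $(y,y\gamma,y\gamma')$ lies in $G'^3$ and $F$ does not vanish there. \fin

\section{A lower bound for the discriminant}

\subsection{}

Let $K$ be a number field and $S={\rm Spec}(\cO_K)$. An {\it arithmetic surface} $\pi:X\to S$ is a regular projective flat $S$-scheme whose generic fibre is a geometrically connected curve; we call $g$ its genus. All archimedean data are invariant under complex conjugation. {\it Arithmetic degrees and intersection numbers are always divided by $[K:{\mathbb Q}]$.} For a hermitian bundle $E$ of rank $r$ on $X$ we thus have a real number
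$$
\Delta(E)=\hat c_1(E)^2-2r\,\ach(E)=-\ach(\End E).
$$
We shall use four known facts.

\smallskip

(A) If $E_{\bar K}$ is semistable, then $\Delta(E)\geq0$. In case of equality the metric is projectively flat, so $E_{\bar K}$ is polystable (\cite{M1}, \cite{M2}).

\smallskip

(B) If $E_{\bar K}$ is polystable, then $E$ has a projectively flat metric (Narasimhan--Seshadri). Such a metric minimizes $\Delta(E)$ (\cite{M1}, Theorem~6.3).

\smallskip

(C) If $L$ is a hermitian line bundle with $\deg L_K=0$, then $\hat c_1(L)^2\leq0$. Equality holds only if a nonzero multiple of $\hat c_1(L)$ comes from $S$ (Faltings--Hriljac; see \cite{M3}, Theorem~B). With (A), this gives $\ach(E)\leq0$ when $E_{\bar K}$ is semistable of degree zero.

\smallskip

(D) Let $E'\subset E$ be a saturated subsheaf which is parallel at every complex embedding, and $Q=E/E'$. Then $E'$ and $Q^{\vee\vee}$ are locally free, and for the induced metrics
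$$
\ach(E)=\ach(E')+\ach(Q^{\vee\vee})-\frac{\log\#(Q^{\vee\vee}/Q)}{[K:{\mathbb Q}]} .
$$
See \cite{M1}, \S7, or \cite{GS2}. There is no Bott--Chern term because the orthogonal splitting is holomorphic.

\subsection{}

Let $x\in X(K)$. We view it as a section of $\pi$; it lies in the smooth locus because $X$ is regular. For each embedding $\sigma:K\to{\mathbb C}$ choose a coordinate $t$, centred at $x_\sigma$, which identifies an open subset of $X_\sigma({\mathbb C})$ with the unit disc. We metrize the normal bundle $T=x^*\cO(x)$ by $\Vert\partial/\partial t\Vert=1$.

We say that $E$ is {\it virtually split} if $E_{\bar K}$ becomes a direct sum of line bundles on some finite \'etale cover of $X_{\bar K}$.

\st{Theorem 2}{There is a constant $c(r)>0$, depending only on $r$, with the following property. Let $X$, $x$, $T$ be as above, and let $\tau\geq1$ satisfy $\adeg T\geq-\tau$. If $E$ is a hermitian bundle of rank $r$ on $X$ which is polystable on $X_{\bar K}$ and not virtually split, then
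$$
\Delta(E)\geq c(r)/\tau .
$$}

\st{Corollary 1}{For every smooth connected projective curve $C$ over $\bar{\mathbb Q}$ and every $r$, there is $\varepsilon(C,r)>0$ such that
$$
\Delta(E)\geq\varepsilon(C,r)
$$
for every number field $K\subset\bar{\mathbb Q}$, every arithmetic surface $X$ over $\cO_K$ with $X_{\bar{\mathbb Q}}\simeq C$, and every hermitian bundle $E$ of rank $r$ on $X$ which is polystable on $C$ and not virtually split.}

Virtually split bundles have to be excluded, as one sees from $L\oplus L^{-1}$ with $L$ of small N\'eron--Tate height. The essential case of Theorem~2 is the following one. It is proved in \S\S2.3--2.9.

\st{Proposition}{For $r\geq2$ there is $c_0(r)>0$ with the following property. Assume that $\adeg T=-\tau$ for an integer $\tau\geq2$. Let $E$ be a flat hermitian bundle of rank $r$, stable on $X_{\bar K}$, whose monodromy group $\Gamma$ at some embedding $\sigma_0$ is not virtually abelian. Then $q=-\ach(E)$ satisfies $q\geq c_0(r)/\tau$.}

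\subsection{}

For a hermitian bundle $V$ on $S$ put $\mu(V)=\adeg V/\rk V$. Let $\mu_{\max}(V)$ be the largest slope of a nonzero submodule, and $\mu_{\min}(V)=-\mu_{\max}(V^\vee)$ the smallest slope of a nonzero torsion free quotient. Consider a nonzero $\cO_K$-linear map $V\to V'$ with archimedean norms at most $e^b$. The saturation of its image has slope at least $\mu_{\min}(V)-b$, and at least $\mu(V)-b$ if the map is injective \cite{Bo}. We use these slope inequalities freely. We also need the bounds
\begin{eqnarray}
\mu_{\max}(V_1\otimes\cdots\otimes V_l)&\leq&\textstyle\sum_j\,(\mu_{\max}(V_j)+\log\rk V_j),\label{tens}\\
\mu_{\max}(\Sym^bV)&\leq&b\,(\mu_{\max}(V)+2\rk V\log\rk V),\label{sym}
\end{eqnarray}
where $\Sym^bV$ is metrized as a quotient of $V^{\otimes b}$ (\cite{Ch}, Theorem~1.1; \cite{Gau}, Theorem~7.1).

Under the hypotheses of the Proposition, $q\geq0$ by (C). We set
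$$
E_0=x^*E,\quad W=\Hom(\pi^*E_0,E),\quad W_0=x^*W=\End(E_0),\quad N=r^2 .
$$
Now $P_n$ denotes the $\cO_K$-module $\Sym^nW_0^\vee$, of rank $D_n$. It carries two metrics. The {\it standard metric} is the quotient metric: the monomials $z^\alpha$ in orthonormal coordinates are orthogonal, of square norm $\alpha!/n!$. The {\it unitary metric} $\Vert\cdot\Vert_U$ is the $L^2$-norm on the unitary group of $E_{0,\sigma}$, for the Haar probability measure.

Let $\Vert f\Vert_\infty$ be the supremum of $|f|$ on the unit ball of the operator norm. It is attained on the unitary group. As $P_{n,\sigma}$ is stable under translation by that group,
\begin{equation}\label{sup}
\Vert f\Vert_U\leq\Vert f\Vert_\infty\leq\sqrt{D_n}\,\Vert f\Vert_U .
\end{equation}
Likewise, the standard norm is within a factor $\sqrt{D_n}$ of the supremum on the hermitian unit ball. Hence the two metrics differ by a factor at most $e^{c_1n}$. Both are invariant under monodromy, so both define flat metrics on $\Sym^nW^\vee$.

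Here and below, numerical constants $c_1,c_2,c_3$ depend only on $r$. The integer $n$ will tend to infinity through the multiples of a fixed integer. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on all the data which stay fixed in this limit.

\subsection{}

We now metrize $A=\cO(x)$. Let $\chi(y)$ be a smooth convex function on ${\mathbb R}$, equal to $-y-1$ for $y\leq-3/2$ and to $0$ for $y\geq-1/2$. Define $-\log\Vert1\Vert$ to be $\chi(\log|t|)$ on each disc and $0$ outside. This metric has semipositive curvature. A convex combination with a small proportion of a positively curved metric gives a metric of positive curvature such that $-\log\Vert1\Vert\geq-1$ everywhere, and $e^{-1}\leq\Vert t^{-1}\Vert\leq e^2$ on the discs. We fix this metric. Then
\begin{equation}\label{AA}
\hat c_1(A)^2=\adeg x^*A-\frac1{[K:{\mathbb Q}]}\int_{X({\mathbb C})}\log\Vert1\Vert\,c_1(A)\geq-\tau-3\geq-4\tau .
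\end{equation}

Fix a rational number $\delta>0$, put $a=\delta n$, and let
$$
\Lambda=H^0(X,\Sym^nW^\vee\otimes A^a).
$$
For $n$ large its rank is $(a+1-g)D_n$. Either metric on $P_n$, together with a fixed volume form on $X({\mathbb C})$, defines an $L^2$-metric on $\Lambda$. Integrating over the disc only, we see that the coefficients in (\ref{exp}) satisfy $\sum_i\Vert s_i\Vert^2/(i+1)\leq O(1)\,e^{2a}\Vert s\Vert^2$. Hence
\begin{equation}\label{cauchy}
\log\Vert s_i\Vert\leq\log\Vert s\Vert+a+O(\log n)\qquad\mbox{for }i=O(n).
\end{equation}

\st{Lemma 4}{For both metrics,
$$
\adeg\Lambda\geq a\,\adeg P_n-(qn^2+2\tau a^2)D_n+o(n^2D_n).
$$}

\pf The two metrics on $P_{n,\sigma}$ are related by a positive self-adjoint operator commuting with the monodromy. Its eigenspaces decompose $\Sym^nW_\sigma^\vee$ orthogonally into flat bundles. A summand of rank $\rho$ contributes a subspace of dimension $(a+1-g)\rho$ to $\Lambda_\sigma$. So $\adeg\Lambda-(a+1-g)\,\adeg P_n$ is the same for both metrics. As $\adeg P_n=O(nD_n)$, we need only treat the standard metric.

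Let $p:{\mathbb P}\to X$ be the bundle of lines in $W$. Write $H=\hat c_1(\cO(1))$, and also $A$ for $p^*\hat c_1(A)$. The class $H+\delta A$ has positive curvature. We have $\Lambda=H^0({\mathbb P},\cO(n)\otimes p^*A^a)$, and the $L^2$-norm on ${\mathbb P}({\mathbb C})$ differs from ours by a factor $e^{O(\log n)}$. The higher cohomology can be computed on $X$, so $H^1$ is finite and $H^i=0$ for $i\geq2$. The arithmetic Riemann--Roch theorem \cite{GS1} and the estimate of the analytic torsion in \cite{BV} give
\begin{equation}\label{RR}
\adeg\Lambda-\frac{\log\#H^1}{[K:{\mathbb Q}]}=\frac{n^{N+1}}{(N+1)!}\,(H+\delta A)^{N+1}+o(n^{N+1}).
\end{equation}
No positivity on the finite fibres is required here. Similarly $\adeg P_n=\eta\,n^N/N!+o(n^N)$, where $\eta$ is the degree of $H^N$ on $p^{-1}(x)$.

Since $W$ is flat, the form $c_1(\cO(1))$ is locally pulled back from ${\mathbb P}^{N-1}({\mathbb C})$, and its $N$-th power vanishes. Hence $H^NA=\eta$. Moreover $H^{N-1}A^2=\hat c_1(A)^2$ and $A^3=0$. Finally we have the relation (\cite{M1}, (1.9.1))
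$$
H^N+\hat c_1(W)H^{N-1}+\hat c_2(W)H^{N-2}=(0,\beta),
$$
where $\beta$ is built from Bott--Chern forms of the tautological sequence. This form has type $(N-1,N-1)$ and is also locally pulled back from ${\mathbb P}^{N-1}({\mathbb C})$. So the products of $(0,\beta)$ by $H$ and by $\hat c_1(W)$ vanish, and
$$
H^{N+1}=\hat c_1(W)^2-\hat c_2(W)=\ach(W)+\tfrac12\,\hat c_1(W)^2 .
$$
By (A) this is at least $(N+1)\,\ach(W)$. Since $\deg E_K=0$, we have $\ach(W)=-rq\geq-Nq$. The lemma follows by expanding (\ref{RR}) and using (\ref{AA}) and $D_n\sim n^{N-1}/(N-1)!$. \fin

\subsection{}

Let $w\geq2$ be an integer, and let $Z\subset W_0$ be either a direct summand or the point $1\in\End(E_0)$. In the first case let $B_b$ be the $b$-th graded piece of $P_n$ for the order of vanishing along $Z$. In the second case let $B_b=P_b$. In both cases, a polynomial of order at least $b$ along $Z$ has a term of order $b$ in $B_b$.

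Locally on $S$, choose an equation $t$ of $x$, and a trivialization of $W$ on the formal neighbourhood of $x$ extending the identity of $W_0$. A nonzero $s\in\Lambda$ then has an expansion (\ref{exp}) with integral coefficients. Let $\nu=\min_i(wi+\ord_Zs_i)$. When $wi+b=\nu$, let $s_{i,b}$ be the term of order $b$ of $s_i$. We define
\begin{equation}\label{init}
{\rm in}(s)=\sum_{wi+b=\nu}t^{i-a}\otimes s_{i,b}\ \in\bigoplus_{wi+b=\nu}T^{a-i}\otimes B_b .
\end{equation}
A change of trivialization modifies a term of orders $(i,b)$ by terms of orders $(i+j,b')$ with $j\geq1$ and $b'\geq b-j$. These have larger weight, because $w\geq2$. A change of $t$ acts on (\ref{init}) only through its linear part, that is, as a change of basis of $T$.

So $\nu$ and ${\rm in}(s)$ do not depend on the choices, and they can be computed at each $\sigma$ in the flat trivialization. In particular $\nu=v_{Z,w}(s)$. This function filters $\Lambda$ by saturated submodules, and (\ref{init}) is an injective $\cO_K$-linear map on the $\nu$-th graded piece.

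\subsection{}

Put $\theta=\mu_{\max}(E_0)-\mu_{\min}(E_0)$. The next lemma is in the spirit of Bogomolov's restriction theorem. It shows that $E_0$ is almost semistable when $\tau q$ is small.

\st{Lemma 5}{For every integer $w\geq r$ we have $\theta\leq N(N+1)(wq+4\tau/w)$.}

\pf We use the standard metric and take $a=n/w$. Let $V\subset E_0$ be a direct summand of rank $r'$, with $0<r'<r$. Put $Z=\Hom(E_0,V)$ and $\bar b=n(1-r'/r)$.

Choose a complete flag of direct summands of $W_0$ containing $Z$, and let $l_1,\ldots,l_N$ be the degrees of its successive quotients. Thus $\sum_jl_j=0$ and $\sum_{j\leq rr'}l_j=\adeg Z$. The flag filters $B_b$, with rank one quotients indexed by the $\alpha\in{\mathbb N}^N$ such that $|\alpha|=n$ and $\sum_{j\leq rr'}(\alpha_j-n/N)=\bar b-b$. The quotient of index $\alpha$ has degree
\begin{equation}\label{mon}
-\sum_j\alpha_jl_j+\frac12\log\frac{n!}{\alpha!}=O(n).
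\end{equation}
Give all $\alpha$ with $|\alpha|=n$ the same probability. The mean of $\alpha_j$ is $n/N$. The covariance of $\alpha_i$ and $\alpha_j$ is asymptotic to $(N\delta_{ij}-1)\,n^2/(N^2(N+1))$. The covariance of $\alpha_j$ and $\log\alpha!$ is zero, since it does not depend on $j$ and $\sum\alpha_j$ is constant. Therefore $\sum_b(\bar b-b)\rk B_b=0$ and
\begin{equation}\label{cov}
\sum_b(\bar b-b)\,\adeg B_b=-\frac{\adeg Z}{N(N+1)}\,n^2D_n+o(n^2D_n).
\end{equation}

By Lemma~1 and \S2.5, the graded module of $\Lambda$ embeds in the orthogonal sum $B$ of the $T^{a-i}\otimes B_b$ with $0\leq b\leq n$, $i\geq0$ and $wi+b\leq n+\bar b$. By (\ref{cauchy}) the norm of this embedding is at most $e^{a+O(\log n)}$. For a given $b$, the number of indices $i$ is $a+(\bar b-b)/w+O(1)$. Hence $\rk B=aD_n+O(D_n)$, and the cokernel has rank $O(D_n)$. By (\ref{mon}) we have $\mu_{\min}(B)\geq-O(n)$. It follows that
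$$
\adeg\Lambda\leq\adeg B+a^2D_n+o(n^2D_n).
$$
Since $i\leq2a$, we have $\adeg T^{a-i}\leq\tau a$, and so
$$
\adeg B\leq a\,\adeg P_n+\frac1w\sum_b(\bar b-b)\,\adeg B_b+\tau a^2D_n+o(n^2D_n).
$$
Comparing with Lemma~4 and (\ref{cov}), we obtain $\adeg Z\leq N(N+1)(wq+4\tau/w)$. This proves the lemma, because $r\geq2$ and
$$
\adeg Z=rr'\,(\mu(V)-\mu(E_0))=r(r-r')\,(\mu(E_0)-\mu(E_0/V)).\eqno\Box
$$

\subsection{}

From now on we use the unitary metric. We claim that
\begin{equation}\label{mumin}
\mu_{\min}(P_n)\geq-\theta n+o(n).
\end{equation}
We recall a theorem of Zhang (\cite{Z}, Theorems~3.5 and 4.2, Corollary~5.7). Let $L$ be an ample line bundle on a regular projective arithmetic variety, with a smooth metric of semipositive curvature. Assume that the heights of all algebraic points exceed a positive constant. Then, for $n$ large, $H^0(L^n)$ is generated by sections of supremum norm less than one.

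On the space of lines in $W_0$, metrize $\cO(-1)$ by the norm $({\rm tr}\,(y^*y)^l)^{1/2l}$, where $l\geq1$ is an integer. The dual metric is smooth and semipositive, since the logarithm of a norm is plurisubharmonic. This norm lies between the operator norm and $r^{1/2l}$ times the operator norm. By the slope inequality, every nonzero endomorphism of $E_0\otimes\bar K$ has height at least $-\theta$. So, for $\eta>0$ and $n$ large, $P_n$ is generated by elements with $\log\Vert f\Vert_\infty\leq(\theta+\eta+(\log r)/2l)\,n$ at every $\sigma$. Hadamard's inequality in the quotients of $P_n$ now gives (\ref{mumin}), since $\eta$ and $l$ are arbitrary.

Let $d$ and $F$ be as in Lemma~3. The spaces $I(n,m)$ and the numbers $h(n,m)$ refer to the group $\Gamma$, at the embedding $\sigma_0$.

\st{Lemma 6}{If $U\subset P_n$ is a saturated submodule with $U_{\sigma_0}\subset I(n,m)$, then
$$
\adeg(P_n/U)\geq\frac n{2d}\,h(n/2,m)-(\theta n+o(n))\rk(P_n/U),
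$$
uniformly in $U$ and $m$.}

\pf Put $j=n/2d$. Being invariant under conjugation, $F^j$ defines an element of $P_{n/2}^{\otimes3}$. Its norm is at most $e^{-4j}$ at every $\sigma$. Let $\Phi\subset P_{n/2}$ be the part of the Harder--Narasimhan filtration with slopes at least $j$. By (\ref{tens}), the maximal slope of $(P_{n/2}/\Phi)^{\otimes3}$ is less than $4j$ for $n$ large. So the image of $F^j$ in this module is zero.

If all elements of $\Phi_{\sigma_0}$ vanished on a component $G'$ of the Zariski closure $G$ of $\Gamma$, then $F$ would vanish on $G'^3$, contrary to Lemma~3. Hence a general $f\in\Phi_{\sigma_0}$ is nonzero on a subset of $\Gamma$ which is Zariski dense in $G$. Vanishing to order at least $m$ is a closed condition on the point. So, for $f'\in P_{n/2,\sigma_0}$, the relation $ff'\in I(n,m)$ implies $f'\in I(n/2,m)$. Therefore the multiplication map
$$
\Phi\otimes P_{n/2}\longrightarrow P_n/U
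$$
has rank at least $h(n/2,m)$. Its norm is $e^{O(\log n)}$ by (\ref{sup}). By the dual of (\ref{tens}) and by (\ref{mumin}), the saturation of its image has slope at least $j-\theta n/2+o(n)$. The quotient of $P_n/U$ by this saturation, if nonzero, has slope at least $-\theta n+o(n)$, again by (\ref{mumin}). Adding the two degrees gives the result. \fin

\subsection{}

Assume in this paragraph that $\theta\leq1$. Fix an integer $k\geq2$ and a rational $\delta>0$ with
\begin{equation}\label{cond}
\tau\delta\,kD_k<1 .
\end{equation}
Put $m=n/k$, $a=\delta n$ and $h=h(n/2,m)$. We apply \S2.5 with $Z=\{1\}$ and $w=\tau$. Let
$$
\Lambda'=\{s\in\Lambda\ :\ v_{1,\tau}(s)\geq Nm\},\qquad R=\rk(\Lambda/\Lambda').
$$
The space $I(n,Nm)$ is stable under $\Gamma$, so it defines a parallel subbundle of $\Sym^nW^\vee_{\sigma_0}$. The sections of this subbundle twisted by $A^a$ lie in $\Lambda'_{\sigma_0}$. By \S1.1 and Lemma~2,
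\begin{equation}\label{rank}
R\leq(a+1)\,h(n,Nm)\leq(a+1)N^Nh,\qquad h\geq(k^{1-N}+o(1))\,D_n .
\end{equation}

We first bound $\adeg(\Lambda/\Lambda')$ from above. Its graded pieces embed by (\ref{init}) in sums of modules $T^{a-i}\otimes P_b$ with $\tau i+b<Nm$. We have $\adeg T^{a-i}\leq\tau i\leq Nm$. Since $\theta\leq1$, the bounds (\ref{tens}), (\ref{sym}) and the comparison of metrics in \S2.3 give $\mu_{\max}(P_b)\leq c_2b$. Cauchy's inequality, on the ball of centre $1$ and radius $1/k$ for the operator norm, gives
$$
\Vert s_{i,b}\Vert_\infty\leq k^b(1+1/k)^n\,\Vert s_i\Vert_\infty\leq k^{Nm}e^m\,\Vert s_i\Vert_\infty .
$$
With (\ref{sup}) and (\ref{cauchy}) we conclude that
\begin{equation}\label{upper}
\adeg(\Lambda/\Lambda')\leq R\,(c_3\,m\log k+a+o(n)).
\end{equation}

For the lower bound, filter $\Lambda'$ by the least index $i\leq a$ such that $s_i\neq0$. The leading coefficient embeds the $i$-th graded piece, with finite cokernel, in $T^{a-i}\otimes U_i$ for some saturated submodule $U_i\subset P_n$. Here $\adeg T^{a-i}\leq0$, so (\ref{cauchy}) gives
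$$
\adeg\Lambda'\leq\sum_{i=0}^a\adeg U_i+a^2D_n+o(n^2D_n).
$$
Subtracting this from Lemma~4, we get
$$
\adeg(\Lambda/\Lambda')\geq\sum_{i=0}^a\adeg(P_n/U_i)-(qn^2+3\tau a^2)D_n+o(n^2D_n).
$$
Condition (\ref{cond}) means that $\tau aD_k<m$. So Theorem~1 applies and shows that $U_{i,\sigma_0}\subset I(n,m)$ for all $i$. Furthermore $\sum_i\rk(P_n/U_i)=R+gD_n$. By Lemma~6,
\begin{equation}\label{lower}
\adeg(\Lambda/\Lambda')\geq\frac{(a+1)nh}{2d}-\theta nR-(qn^2+3\tau a^2)D_n+o(n^2D_n).
\end{equation}
Compare (\ref{upper}) with (\ref{lower}), divide by $(a+1)nh$, use (\ref{rank}), and let $n$ go to infinity. The result is
\begin{equation}\label{main}
\frac1{2d}\leq N^N\Bigl(\theta+c_3\,\frac{\log k}k+\delta\Bigr)+k^{N-1}\Bigl(\frac q\delta+3\tau\delta\Bigr).
\end{equation}

\subsection{}

Put $\kappa=1/(10d)$. We choose, in this order and in terms of $r$ only, an integer $k\geq2$, a rational $\delta_0$ with $0<\delta_0<1/(kD_k)$, an integer $w_0\geq r$ and a real $c_0>0$, such that each of the four numbers
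$$
N^Nc_3\,\frac{\log k}k,\qquad(N^N+3k^{N-1})\,\delta_0,\qquad\frac{4N^{N+1}(N+1)}{w_0},
$$
$$
c_0\Bigl(N^{N+1}(N+1)\,w_0+\frac{k^{N-1}}{\delta_0}\Bigr)
$$
is at most $\kappa$. Suppose that $q<c_0/\tau$. Lemma~5 with $w=w_0\tau$ gives
$$
\theta\leq N(N+1)(w_0c_0+4/w_0)\leq1 .
$$
So (\ref{main}) holds with $\delta=\delta_0/\tau$. Its left side is $5\kappa$ and its right side is at most $4\kappa$. This contradiction proves the Proposition. \fin

\subsection{}

We now prove Theorem~2. We may replace $K$ by a finite extension $K'$, and $X$ by a desingularization of $X\otimes\cO_{K'}$ which is an isomorphism over the smooth locus. This changes neither $\Delta(E)$ nor $\adeg T$. So we assume that $K$ is totally imaginary, and that the polystable bundle $\End(E_K)$ is a direct sum of geometrically stable bundles. By (B) we may assume that $E$ is projectively flat, so that $\End E$ is flat. Shrinking the discs, we arrange that $-\adeg T$ is an integer between $2$ and $2\tau$.

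Fix an embedding $\sigma_0$, and suppose that the monodromy of $\End E_{\sigma_0}$ is virtually abelian. On a finite \'etale cover it then lies in a torus of $PU(r)$, which is conjugate to a subgroup of the diagonal torus. The diagonal idempotents are parallel, and they split $E_{\sigma_0}$ into line bundles on this cover. The cover is defined over $\bar K$, and so is some such splitting. This contradicts the hypothesis.

Hence some stable summand of $\End(E_K)$ has a monodromy group which is not virtually abelian. Let $E'\subset\End E$ be its saturation, of rank $r'$ with $2\leq r'\leq r^2$. The quotient is generically semistable of degree zero. By (C), (D) and the Proposition,
$$
\Delta(E)=-\ach(\End E)\geq-\ach(E')\geq\frac{c_0(r')}{2\tau}.\eqno\Box
$$

\subsection{}

To prove Corollary~1 we must bound $\tau$ independently of $K$ and $X$. Recall that, after a finite extension of the ground field, any model of a curve is dominated by a regular semistable one \cite{Liu}. We can therefore fix a semistable model $X_0$ of $C$ over some $\cO_{K_0}$, with a morphism $\varphi:X_0\to{\mathbb P}^1$ which is nonconstant on $C$. We also fix a smooth metric on its relative dualizing sheaf $\omega$.

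Given $X$ and $E$, we may enlarge $K$ and pull $E$ back to a model dominating $X$. So we assume that $K$ is totally imaginary and that there is a birational morphism $X\to X_0\otimes\cO_K$. As the target is normal, this is an isomorphism outside finitely many closed points of the target. Let $\Sigma\subset X_0$ be the finite set made of their images and of the singular points of the fibres.

Let $\zeta$ be a root of unity of large prime order $\ell$. Its reductions in characteristic different from $\ell$ have order $\ell$, so its closure in ${\mathbb P}^1$ avoids $\varphi(\Sigma)$. Choose $x\in C(\bar{\mathbb Q})$ with $\varphi(x)=\zeta$. After a base change as in \S2.10 we have $x\in X(K)$, and $T=x^*\omega^{-1}$ as an $\cO_K$-module.

The Weil height of $\varphi(x)$ is zero and $\varphi^*\cO(1)$ is ample on $C$. So $\adeg x^*\omega$ is bounded in terms of $X_0$ and $\varphi$. By compactness, every point of $X_0({\mathbb C})$ is the centre of a coordinate disc for which the length of $\partial/\partial t$, in the fixed metric, exceeds a fixed positive constant. With these discs $\adeg T$ is bounded below independently of $K$, $X$ and $E$, and Theorem~2 applies. \fin

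\section{The case of equality}

\subsection{}

\st{Theorem 3}{Let $E$ be a hermitian bundle on an arithmetic surface $X$, with $E_{\bar K}$ semistable. The following conditions are equivalent.

{\rm i)} $\Delta(E)=0$.

{\rm ii)} There exist a finite extension $K'$ of $K$, an arithmetic surface $\pi':Y\to{\rm Spec}(\cO_{K'})$, an $S$-morphism $f:Y\to X$ inducing a finite \'etale cover $Y_{K'}\to X_{K'}$, and an isometric isomorphism
$$
f^*E\simeq L\otimes\pi'^*V,
$$
where $L$ is a hermitian line bundle on $Y$ and $V$ is a hermitian bundle on ${\rm Spec}(\cO_{K'})$.}

\pf A pull-back as in ii) multiplies $\Delta$ by the degree of the cover. Since $\Delta(L\otimes\pi'^*V)=\Delta(\pi'^*V)=0$, ii) implies i).

Assume i). We may replace $X$ by any $Y$ as above, and in particular assume that $X(K)$ is not empty. By (A), $E$ is projectively flat and generically polystable. By Theorem~2 it is virtually split. So we may assume that $E_K$ is a direct sum of line bundles, necessarily of the same degree.

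Let $0=E^0\subset E^1\subset\cdots\subset E^r=E$ be the saturations of the partial sums. They have the slope of $E$, so they are parallel. Put $Q_i=E^i/E^{i-1}$ and $L_i=Q_i^{\vee\vee}$. By (D),
$$
0=\Delta(E)=-\sum_{i<j}\hat c_1(L_i\otimes L_j^{-1})^2+2r\sum_i\frac{\log\#(L_i/Q_i)}{[K:{\mathbb Q}]} .
$$
By (C) every term vanishes. Hence $Q_i=L_i$, and a positive power of $L_i\otimes L_1^{-1}$ comes from $S$. In particular $L_i\otimes L_1^{-1}$ is torsion on $X_K$.

After a further cover, these torsion bundles are trivial on $X_K$ and $X$ is semistable \cite{Liu}. We repeat the construction on this new surface. Now $L_i\otimes L_1^{-1}$ is defined by a vertical divisor, a multiple of which is a combination of fibres. As the fibres are reduced, $L_i\otimes L_1^{-1}$ itself comes from $S$.

The module $H^1(X,\cO_X)$ is torsion free, because $X$ is semistable. So an extension of two bundles coming from $S$ splits as soon as it splits on $X_K$. By induction on $i$, each $E^i\otimes L_1^{-1}$ comes from $S$. Thus $E\otimes L_1^{-1}\simeq\pi^*V$. The metric of this bundle is flat, so its holomorphic sections are parallel, and the metric comes from $V$. \fin

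\subsection{}

Now let $X$ be an integral projective flat $S$-scheme whose generic fibre is smooth and geometrically connected, of any dimension $n\geq1$. Let $H$ be an arithmetically ample hermitian line bundle on $X$. This means that $H$ is relatively ample with positive curvature, and that all horizontal subvarieties have positive height. Part i) below is the affirmative answer to \cite{M3}, Question~3.3.

\st{Corollary 2}{Let $E$ be a hermitian bundle of rank $r$ on $X$ such that $E_{\bar K}$ is slope semistable with respect to $H$.

{\rm i)} If $c_1(E_K)\,c_1(H_K)^{n-1}=0$ and $\ach(E)\,\hat c_1(H)^{n-1}=0$, then $E_\sigma$ is flat with finite monodromy, for every $\sigma$.

{\rm ii)} If $(2r\,\hat c_2(E)-(r-1)\,\hat c_1(E)^2)\,\hat c_1(H)^{n-1}=0$, then $E_\sigma$ is projectively flat with finite projective monodromy, for every $\sigma$.}

\pf Part ii) is part i) applied to $\End E$. In case i), the metric of $E$ is flat by \cite{M3}, Theorem~3.1. We reduce to $n=1$ as Moriwaki does in the proof of \cite{M3}, Proposition~3.2.

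If $n\geq2$, some power of $H$ has a section whose divisor is the sum of smooth fibres and of a horizontal component $Y$ with smooth and geometrically connected generic fibre ({\it loc.\ cit.}). The form ${\rm ch}_2(E)$ vanishes, and so does the number ${\rm ch}_2(E)\,c_1(H)^{n-2}$ on each fibre. Hence $\ach(E)\,\hat c_1(H)^{n-2}$ vanishes on $Y$. The restriction of $E$ to $Y$ is flat, so it satisfies the hypotheses of i). By the Lefschetz theorem, $\pi_1(Y_\sigma)$ maps onto $\pi_1(X_\sigma)$. By induction and desingularization we may therefore assume that $X$ is an arithmetic surface.

In that case $\Delta(E)=\hat c_1(E)^2$, so both numbers vanish by (A) and (C). By Theorem~3, $E_{\bar K}$ becomes isomorphic to $L^{\oplus r}$ on a finite \'etale cover. By (C) the bundle $\det E_K$ is torsion, and hence so is $L$. Thus $E_{\bar K}$ is trivial on a further finite \'etale cover. A flat hermitian bundle which is holomorphically trivial on a compact curve has trivial monodromy. So the monodromy of $E_\sigma$ is finite. \fin

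\end{document}
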